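\documentclass[a4paper,envcountsect,envcountsame]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cell}{cell}

\title{Near-Optimal Triangulations of\\ Polynomial Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
  An arrangement of $n$ algebraic hypersurfaces of bounded degree in
  $\R^d$ has $O(n^d)$ faces, but its triangulation by the cylindrical
  method has size $n^{2^{O(d)}}$. Vertical decompositions are much
  smaller, but they are not cell complexes. We prove that an
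  arrangement in general position has a triangulation with
  $n^{d+o(1)}$ simplices. It also has a regular cell complex with
  $O(n^{d+\eps})$ cells of constant complexity, computable in expected
  time $O(n^{d+\eps})$. The proof builds a \emph{cylindrical
  decomposition on the fly} along a tree of polynomial guards. The
  exponent $d$ is optimal, and some hypothesis on the position is
  necessary. Finally, the same construction shows that the largest
  simplicial volume of a polygonal link with $n$ edges is
  $n^{3/2+o(1)}$.
\end{abstract}

\section{Introduction}

\paragraph{Arrangements.} A family of $n$ real polynomials of bounded
degree cuts $\R^d$ into faces, the maximal connected sets on which all
signs are constant. For fixed $d$ there are $O(n^d)$ faces~\cite{BPR}.
One face may be bounded by all the hypersurfaces and have a complicated
topology, so algorithms usually begin by cutting the faces into simple
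cells. If the cells are to describe the topology of the arrangement,
they must also fit together: the boundary of a cell has to be a union
of cells. One then obtains a cell complex, and from it a triangulation.

\paragraph{Decompositions and cell complexes.} In suitable
coordinates, the cylindrical decomposition of Collins~\cite{Collins}
is a cell complex~\cite{SS83,DLS}. Its size is $n^{2^{O(d)}}$. The
vertical decomposition of Chazelle, Edelsbrunner, Guibas and
Sharir~\cite{CEGS} lowers the exponent to $2d-3+\eps$ for $d\geq3$,
and Koltun~\cite{Koltun} improved this to $2d-4+\eps$ for $d\geq 4$
(see~\cite{AES} for recent work). As pointed out in~\cite{CEGS}, the
result is no longer a cell complex. This leaves the question whether
one can have both a cell complex and an exponent linear in $d$. It is
the combinatorial side of the long-standing problem of singly
exponential triangulation~\cite{BK}. To our knowledge, the bound of
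Collins is the best published one in arbitrary dimension, even for
hypersurfaces in general position. Topological algorithms have
therefore avoided triangulations. Basu~\cite{Basu03} computes the
$\ell$-th Betti number of a union from a complex of size
$O(n^{\ell+2})$, and Basu and Karisani~\cite{BK} build complexes that
capture the homotopy type up to a fixed dimension. Neither gives the
homeomorphism type.

\paragraph{Contribution.} We answer the question for arrangements in
general position, with the optimal exponent. If no $d+1$ hypersurfaces
share a point, then the arrangement, restricted to a box, has a
triangulation with $n^d2^{O(\sqrt{\log n})}$ simplices. It also has a
cell complex with $O(n^{d+\eps})$ cells of constant complexity, which
can be computed with all its incidences in expected time
$O(n^{d+\eps})$. Singularities and tangencies are allowed. The number
of simplices is optimal up to the factor $2^{O(\sqrt{\log n})}$, and we
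show that no exponent linear in $d$ holds for all degenerate
arrangements. The dimension and the degrees are fixed throughout: we do
not improve the dependence of the constants on them.

Our construction resembles the treatment of polynomial interrupt timed
automata by B\'erard, Haddad, Picaronny, Safey El Din and
Sassolas~\cite{PolITA}. They abstract a hierarchical system with
polynomial guards by a cylindrical decomposition, and build on the fly
only the part that the current configuration needs. We also use
cylindrical decompositions, on a hierarchy of nested regions. Each point is run through a
tree of guards, and receives its cell in the cylindrical decomposition
of the few polynomials that it has met. Different points thus use
different decompositions. We show that when the guards are closed,
these local cells form a single cell complex.

The guards come from polynomial partitioning~\cite{GK,Guth}. Its
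recursive use with a small degree goes back to~\cite{ST,AMS}, and the
closest earlier construction is the point location tree of Agarwal,
Aronov, Ezra and Zahl~\cite{AAEZ}. Such a tree gives no control on how
different branches meet. Our second step is to provide this control:
every point lies in at most $d+1$ closed leaves, and the number of ways
in which leaves meet is barely larger than the number of leaves.

The method has two further consequences. Degenerate arrangements admit
complexes of the same size up to homotopy. A polygonal link with $n$
edges lies in a triangulation of the $3$-sphere of size
$n^{3/2+o(1)}$, whereas a planar diagram gives a quadratic bound, and
the exponent $3/2$ is optimal.

\paragraph{Outline.} Section~\ref{sec:def} fixes the definitions and
the results that we quote. Section~\ref{sec:cad} develops the
on-the-fly decomposition. The main theorem and the algorithm are in
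Section~\ref{sec:main}. Lower bounds and extensions follow in
Section~\ref{sec:ext}, and Section~\ref{sec:conc} concludes.

\section{Arrangements and cell complexes}
\label{sec:def}

\subsection{Definitions}

We fix a dimension $d\geq1$ and a bound $b\geq1$. Unless stated
otherwise, constants depend only on $d$ and $b$, and logarithms are in
base $2$. We work in $B=[-1,1]^d$; any other box reduces to $B$ by an
affine map. We write $Z(f)$ for the real zero set of a polynomial $f$
and $\cl S$ for the closure of $S$.

A \emph{sign set} of a finite family of polynomials is a nonempty set
obtained by prescribing the sign of each member. A set has
\emph{complexity} at most $k$ if it is a union of sign sets of at most
$k$ polynomials of degree at most $k$. The \emph{chambers} of a nonzero
polynomial $P$ are the connected components of $\R^d\setminus Z(P)$.
Their closures cover $\R^d$.

\begin{definition}[Arrangement]
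  An \emph{arrangement} is a list $\A=(f_1,\dots,f_n)$ of $n\geq2$
  nonconstant polynomials of degree at most $b$ in $\R[X_1,\dots,X_d]$.
  It has \emph{multiplicity} at most $\mu\geq1$ if at every point of
  $B$ at most $\mu$ of them vanish. It is in \emph{general position}
  if it has multiplicity at most $d$.
\end{definition}

\begin{definition}[Cell complex]
  A \emph{cell complex} is a finite partition of $B$ into
  semi-algebraic sets, called cells, such that for every cell $C$:
  \begin{itemize}
  \item some semi-algebraic homeomorphism from a closed ball onto
    $\cl C$ maps the open ball onto $C$ (a point is a ball of
    dimension $0$);
  \item $\cl C$ is a union of cells.
  \end{itemize}
  The \emph{star} of $C$ is the set of cells whose closure contains
  $C$. The complex is a \emph{triangulation} if its cells are the images
  of the open simplices of a simplicial complex under one
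  semi-algebraic homeomorphism.
\end{definition}

Our cell complexes are thus regular CW complexes. A complex is
\emph{adapted} to a set if this set is a union of cells. It is adapted
to $\A$ if it is adapted to every $B\cap Z(f_i)$. Cells being
connected, each $f_i$ then has a constant sign on each cell.

\begin{lemma}\label{lem:bary}
  A cell complex with $N$ cells and stars of size at most $s$ is
  refined by a triangulation with at most $Ns^d$ simplices.
\end{lemma}
\begin{proof}
  We take the barycentric subdivision, whose simplices are the chains
  of cells for inclusion of closures. The homeomorphism is built by
  increasing dimension: once the boundary of a cell is triangulated, we
  identify its closure with a ball and cone from the centre. A chain has
  at most $d+1$ members, all in the star of the smallest one. \qed
\end{proof}

\subsection{Tools from real algebraic geometry}

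We use the following standard facts~\cite{BCR,BPR}.
\begin{description}
\item[(F1)] Let $S$ be a nonempty semi-algebraic set and $g:S\to\R$ a
  semi-algebraic function. Then $\dim(\cl S\setminus S)<\dim S$, and
  $\dim g^{-1}(t)<\dim S$ for all but finitely many $t$. A
  semi-algebraic set with empty interior lies in the zero set of a
  nonzero polynomial, with coefficients in any real closed subfield of
  $\R$ over which the set is defined.
\item[(F2)] Let the number of variables be fixed, and take $s$
  polynomials of degree at most $\delta$, with $\delta\geq2$. They have
  $(s\delta)^{O(1)}$ sign sets. A set defined from them by a first-order
  formula, and each of its connected components, is a union of sign sets
  of $(s\delta)^{O(1)}$ polynomials of degree $\delta^{O(1)}$.
\item[(F3)] A nonzero polynomial of degree at most $D$, with $D\geq1$,
  has $O(D^d)$ chambers.
\end{description}

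\begin{theorem}[Guth~\cite{Guth}]\label{thm:guth}
  Consider $m$ varieties of dimension at most $k$ in $\R^d$, each
  defined by at most $b$ equations of degree at most $b$. For every
  $D\geq1$, there is a nonzero polynomial of degree at most $D$ each of
  whose chambers meets $O(mD^{k-d})$ of these varieties.
\end{theorem}

\section{Cylindrical decomposition on the fly}
\label{sec:cad}

We first recall how a family of polynomials is completed so that its
sign sets form a cell complex. The point to retain is that this
operation is monotone. We then use it to glue the decompositions met
along a tree.

\subsection{Completing a family of polynomials}

Let $\Qc$ be a finite family of polynomials, and let $\Hc_d$ be the set
of its nonconstant members. For $i=d,\dots,1$, define:
\begin{itemize}
\item $\Qc_i$, the set of nonconstant polynomials among the members of
  $\Hc_i$ and their successive derivatives with respect to $X_i$;
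\item $\Hc_{i-1}\subseteq\R[X_1,\dots,X_{i-1}]$, the set of nonconstant
  subresultant coefficients, with respect to $X_i$, of all pairs of
  members of $\Qc_i$.
\end{itemize}
The \emph{completion} of $\Qc$ is $\Qc^*=\Qc_1\cup\dots\cup\Qc_d$.
Clearly
\begin{equation}\label{eq:mono}
  \Qc\subseteq\Qc' \quad\Longrightarrow\quad \Qc^*\subseteq\Qc'^*.
\end{equation}
If $\Qc$ has $s$ members of degree at most $\delta\geq2$, then $\Qc^*$
has $(s\delta)^{O(1)}$ members of degree $\delta^{O(1)}$.

The coordinates are \emph{good} for $\Qc$ if every member of $\Hc_i$,
and hence of $\Qc_i$, has positive degree and constant leading
coefficient in $X_i$, for all $i$. They are then good for every
subfamily. Good linear coordinates exist. Indeed, for $i=d,\dots,2$,
substitute $X_j+a_jX_i$ for $X_j$, for all $j<i$. This gives the
required form to $\Hc_i$ unless $(a_j)$ lies in a proper algebraic set.
The substitution does not involve $X_{i+1},\dots,X_d$, so it commutes
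with the steps already performed.

The next proposition is classical; see \cite[Section~9.1]{BCR}
and~\cite{SS83,DLS}. We include a proof of the exact form that we need.

\begin{proposition}\label{prop:cad}
  Assume that the coordinates are good for $\Qc$, and let $E$ be a sign
  set of $\Qc^*$.
  \begin{enumerate}
  \item The closure $\cl E$ is obtained by relaxing the strict
    inequalities that define $E$. In particular it is a union of sign
    sets of $\Qc^*$.
  \item If $E$ is bounded, some semi-algebraic homeomorphism from a
    closed ball onto $\cl E$ maps the open ball onto $E$.
  \item The complexity of $E$ is bounded in terms of $d$ and of the
    degrees in $\Qc$.
  \end{enumerate}
\end{proposition}
\begin{proof}
  We use two standard results. The first is the lifting step of the
  cylindrical decomposition (\cite[Section~5.1]{BPR},
  \cite[Section~3.3]{PolITA}). Over a connected semi-algebraic set
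  $C\subseteq\R^{i-1}$ on which $\Hc_{i-1}$ has constant signs, the real
  roots of the members of $\Qc_i$ are continuous semi-algebraic
  functions $\xi_1<\dots<\xi_r$. Moreover, $\Qc_i$ has constant signs on
  each of their graphs and on each band that they delimit. The second is
  Thom's lemma~\cite[Section~2.5]{BCR}. For a family of univariate
  polynomials closed under differentiation, a sign condition defines the
  empty set, a point or an open interval. The relaxed condition defines
  the closure of this set if it is nonempty, and at most one point
  otherwise.

  We argue by induction on $i$ for the sign sets of
  $\Qc_1\cup\dots\cup\Qc_i$ in $\R^i$. By the two results above, they
  are exactly the graphs and bands over the sign sets $C$ of the
  previous level, and they are connected. Let $E$ be one of them and
  $\widehat E$ the relaxed set. Then $\cl E\subseteq\widehat E$, and
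  $\widehat E$ lies over $\cl C$ by induction. We compare the fibres
  $\cl E_x$ and $\widehat E_x$ over a point $x\in\cl C$.

  Suppose that $E$ is the graph of $\xi$. Since leading coefficients are
  constant, $\xi$ is bounded on bounded sets, so $\cl E_x\neq\emptyset$.
  The fibre $\widehat E_x$ is finite, and connected by Thom's lemma.
  Hence both fibres are the same single point, and $\xi$ extends
  continuously to $\cl C$.

  Suppose that $E$ is the band between $\xi$ and $\xi'$, possibly
  infinite. By continuity, $\cl E_x$ is the nonempty closed interval
  with ends $\xi(x)$ and $\xi'(x)$. The conditions on $\Qc_i$ that define
  $E$ are strict. If no $y$ satisfies them over $x$, then $\widehat E_x$
  has at most one point and equals $\cl E_x$. Otherwise $\widehat E_x$ is
  the closure of the set of such $y$. Each such $y$ is in $\cl E_x$,
  because strict conditions persist when $x$ moves slightly into $C$.
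  This proves item~1.

  For item~2, graphs are immediate. For a bounded band, identify $\cl C$
  with the closed unit ball. The function $g=\xi'-\xi$ vanishes on a
  closed subset $Y$ of the unit sphere and is positive elsewhere. Let
  $h(x)=\min_{z\in Y}(1-\langle z,x\rangle)$, or $h=1$ if $Y=\emptyset$.
  This function is continuous, concave and semi-algebraic, vanishes on
  $Y$, and is positive on the rest of the ball. The map
  \[
    (x,y)\mapsto\bigl(x,\ (y-\xi(x))\,h(x)/g(x)\bigr),
  \]
  with last coordinate $0$ when $x\in Y$, is a homeomorphism from
  $\cl E$ onto the convex body $\{(x,t)\mid |x|\leq1,\ 0\leq t\leq h(x)\}$.
  It maps $E$ onto the interior. A radial rescaling turns this body into
  a ball.

  Finally, each $\xi_j$ is the real root of some fixed rank of one
  member of $\Qc_i$. Thus $E$ is defined by a first-order formula of
  bounded size on at most $2d$ members of $\Qc^*$, which gives item~3.
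  \qed
\end{proof}

\subsection{Guarded trees}

\begin{definition}[Guarded tree]
  A \emph{guarded tree} is a finite rooted tree in which every node $u$
  carries a finite family of polynomials $\Qc_u$, and every edge carries
  a closed subset of $B$, its \emph{guard}, such that:
  \begin{itemize}
  \item the family of the root contains the polynomials $1\pm X_j$ that
    define $B$;
  \item the guards of the edges leaving an internal node $u$ cover $B$,
    and each of them is a union of sign sets of $\Qc_u$.
  \end{itemize}
  The \emph{region} $R_u$ is the intersection of $B$ with the guards on
  the path from the root to $u$. The \emph{run} of $x\in B$ is the
  subtree $T(x)=\{u\mid x\in R_u\}$.
\end{definition}

Every internal node of the tree that belongs to $T(x)$ has a child in
$T(x)$. So a run is determined by the leaves that it contains. We fix
coordinates that are good for the union of all the $\Qc_u$, and take
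all completions in these coordinates. For $x\in B$, let
\[
  \Qc(x)=\bigcup_{u\in T(x)}\Qc_u,
\]
and let $\cell(x)$ be the sign set of $\Qc(x)^*$ that contains $x$. As
with the pruned trees of~\cite{PolITA}, nothing is computed for the
branches that $x$ does not enter.

\begin{example}
  Let $d=2$, and let the root have two leaves, with guards $x_1\leq0$
  and $x_1\geq0$. The left leaf carries $X_2-\frac12$ and the right leaf
  carries $X_2+\frac12$. Leave the completion aside. The open left half
  of the square is cut at height $\frac12$ only, and the open right half
  at height $-\frac12$ only. A point with $x_1=0$ runs into both leaves,
  so the common side is cut at both heights. This is what makes the
  boundary of each rectangle a union of cells.
\end{example}

\begin{proposition}[Gluing]\label{prop:glue}
  The sets $\cell(x)$, for $x\in B$, form a cell complex adapted to all
  the regions. Suppose that there are $N$ distinct runs, each with at
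  most $w$ leaves, and that each $\Qc(x)^*$ has at most $M$ sign sets.
  Then there are at most $NM$ cells, and stars have size at most $2^wM$.
\end{proposition}
\begin{proof}
  Let $y\in\cell(x)$. Then $x$ and $y$ give the same signs to $\Qc(x)$.
  So $y\in B$, and at every node of $T(x)$ the two points satisfy the
  same guards. By induction on the depth, $T(y)=T(x)$, and hence
  $\cell(y)=\cell(x)$. The cells therefore form a partition of $B$
  adapted to the regions, with at most $NM$ members. They are balls in
  the required sense by Proposition~\ref{prop:cad}.

  Now let $y\in\cl{\cell(x)}$. Regions are closed, so
  $T(x)\subseteq T(y)$. By~\eqref{eq:mono}, $\Qc(x)^*\subseteq\Qc(y)^*$.
  Thus $\cell(y)$ is contained in the sign set of $\Qc(x)^*$ that
  contains $y$. By Proposition~\ref{prop:cad}, that sign set is contained
  in $\cl{\cell(x)}$. Hence $\cl{\cell(x)}$ is a union of cells.

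  The inclusion $T(x)\subseteq T(y)$ also shows that the cells in the
  star of $\cell(y)$ come from at most $2^w$ runs. \qed
\end{proof}

\section{Small cell complexes for arrangements}
\label{sec:main}

It remains to find a shallow guarded tree with few runs, whose leaves
meet few hypersurfaces. This will give our main result.

\begin{theorem}\label{thm:main}
  There is a constant $c=c(d,b)$ such that the following holds for every
  arrangement $\A$ of $n$ polynomials with multiplicity at most $\mu$.
  \begin{enumerate}
  \item For every $\eps>0$, there is a cell complex adapted to $\A$ with
    $O_\eps(\mu^cn^{d+\eps})$ cells. Its stars have size
    $O_\eps((\mu\log n)^c)$, and the complexity of its cells is bounded
    in terms of $d$, $b$ and $\eps$.
  \item There is a triangulation adapted to $\A$ with at most
    $\mu^cn^d2^{O(\sqrt{\log n})}$ simplices.
  \end{enumerate}
\end{theorem}

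\subsection{Splitting with closed chambers}

Theorem~\ref{thm:guth} concerns open chambers, while guards must be
closed. We isolate the property that we need, in a form that will also
serve in Section~\ref{sec:links}.

\begin{definition}
  Let $\Zc$ be a list of closed sets, each of which is the intersection
  of $B$ with a set of complexity at most $b$. Let $D,q\geq2$ and
  $\lambda\geq1$. A nonzero polynomial of degree at most $D$
  \emph{splits} a sublist of $m$ members if the closure of each of its
  chambers meets at most $m/q+\lambda$ of them. The list $\Zc$ is
  \emph{$(D,q,\lambda)$-splittable} if every sublist can be split.
\end{definition}

\begin{lemma}\label{lem:split}
  There is a constant $c_1\geq2$ such that, if $\A$ has multiplicity at
  most $\mu$ and $D\geq2c_1$, then the list of the sets $B\cap Z(f_i)$ is
  $(D,D/c_1,\mu)$-splittable.
\end{lemma}
\begin{proof}
  By compactness there is $\eta>0$ such that, at every point of $B$, at
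  most $\mu$ indices satisfy $|f_i|\leq\eta$. Consider a sublist of $m$
  members. For each of its indices choose $\eta_i\in(0,\eta)$, avoiding
  finitely many values, so that the nonempty varieties among the
  $Z(f_i-\eta_i)$ and $Z(f_i+\eta_i)$ are distinct. Apply
  Theorem~\ref{thm:guth} to these varieties, with $k=d-1$.

  Let $\tau$ be a chamber whose closure contains a point $x$ of $B$. For
  all but $O(m/D)$ indices $i$ of the sublist, $\tau$ meets neither
  $Z(f_i-\eta_i)$ nor $Z(f_i+\eta_i)$. Take such an $i$ and suppose that
  $\cl\tau$ meets $Z(f_i)$. Then $|f_i|<\eta_i$ somewhere on $\tau$, and
  hence everywhere on $\tau$ by connectedness. So $|f_i(x)|\leq\eta$,
  which happens for at most $\mu$ indices. \qed
\end{proof}

\subsection{Tree construction}

Let $\Zc$ be a $(D,q,\lambda)$-splittable list of $n\geq2$ sets, and let
$L=\lceil\log n/\log q\rceil$. We build a guarded tree with all leaves
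at depth $L$. For a node $u$, let $\Zc_u$ be the sublist of the members
that meet $R_u$. Let $W_\ell(x)$ be the set of nodes of depth $\ell$ in
$T(x)$, and let $\Wc_\ell=\{W_\ell(x)\mid x\in B\}$.

Assume that the tree is built down to depth $\ell<L$. All the nodes $u$
of depth $\ell$ are expanded together, in four steps.

\subsubsection{Splitting.}
For each $u$, take a polynomial $P_u$ that splits $\Zc_u$. Choose
$\theta>0$ smaller than the distance between $\cl\tau$ and $Z$, for
every $u$, every chamber $\tau$ of $P_u$ and every $Z\in\Zc_u$ disjoint
from $\cl\tau$. This is possible because these $Z$ are compact.

\subsubsection{Translation.}
Choose vectors $v_u\in\R^d$ of norm less than $\theta/2$, and let
$\tau_{u,1},\tau_{u,2},\dots$ be the chambers of $P_u(X-v_u)$. We require
that for every $W\in\Wc_\ell$ and every choice of indices
$(i_u)_{u\in W}$,
\begin{equation}\label{eq:A}
  \bigcap_{u\in W}\cl{\tau_{u,i_u}}\neq\emptyset
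  \quad\Longrightarrow\quad
  \bigcap_{u\in W}\tau_{u,i_u}\neq\emptyset .
\end{equation}
Almost every choice of the vectors is suitable. To see this, fix $W$ and
a chamber $\sigma_u$ of $P_u$ for each $u\in W$. The sets $\sigma_u+v_u$
have a common point exactly when $(v_u)_{u\in W}$ belongs to the
semi-algebraic set
\[
  U=\{(x-y_u)_{u\in W}\mid x\in\R^d,\ y_u\in\sigma_u\}.
\]
If their closures have a common point, then $(v_u)_{u\in W}\in\cl U$. By
(F1), $\cl U\setminus U$ has measure zero.

\subsubsection{Thickening.}
Choose $\rho\in(0,\theta/2)$ such that for every $W\in\Wc_\ell$ and every
$(i_u)_{u\in W}$,
\begin{equation}\label{eq:B}
  \min_{x\in B}\ \max_{u\in W}\ \dist(x,\tau_{u,i_u})\leq\rho
  \quad\Longrightarrow\quad
  \bigcap_{u\in W}\cl{\tau_{u,i_u}}\neq\emptyset .
\end{equation}
Such a $\rho$ exists, since the minimum is positive when the
intersection is empty. Then choose radii $\rho_{u,i}\in(0,\rho)$, one at
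a time, and define the \emph{walls}
\[
  S_{u,i}=\{x\in\R^d\mid\dist(x,\tau_{u,i})=\rho_{u,i}\}.
\]
We maintain the following invariant over all depths: any $j$ walls with
distinct labels meet in a set of dimension at most $d-j$, which is empty
if $j>d$. Apply (F1) to $\R^d$ and to each nonempty intersection of
earlier walls. This shows that the invariant excludes only finitely many
values of each new radius.

\subsubsection{Guards.}
The node $u$ receives one child $(u,i)$ per chamber, with the guard
\[
  F_{u,i}=\{x\in B\mid \dist(x,\tau_{u,i})\leq\rho_{u,i}
  \text{ and } \dist(x,\tau_{u,j})\geq\rho_{u,j}\text{ for all }j<i\}.
\]
These sets are closed. They cover $B$: every $x$ satisfies the first
condition for some $i$, and it lies in $F_{u,i}$ for the least such $i$.
By (F2) and (F3), they are unions of sign sets of a family of
$D^{O(1)}$ polynomials of degree $D^{O(1)}$. We take this family,
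together with the $1\pm X_j$, as $\Qc_u$.

\medskip
When depth $L$ is reached, each leaf $u$ receives as $\Qc_u$ the
polynomials that define the members of $\Zc_u$.

\begin{lemma}\label{lem:leaves}
  If $u$ has depth $\ell$, then $|\Zc_u|\leq n/q^\ell+2\lambda$. In
  particular $|\Zc_u|\leq1+2\lambda$ for every leaf.
\end{lemma}
\begin{proof}
  A member that meets $R_{(u,i)}$ belongs to $\Zc_u$. Its distance to the
  chamber $\tau_{u,i}-v_u$ of $P_u$ is at most
  $\rho_{u,i}+|v_u|<\theta$, so it meets the closure of this chamber.
  Hence $|\Zc_{(u,i)}|\leq|\Zc_u|/q+\lambda$. We conclude by induction,
  using $q\geq2$. \qed
\end{proof}

\subsection{Counting the runs}

\begin{lemma}\label{lem:width}
  Every run has at most $d+1$ leaves.
\end{lemma}
\begin{proof}
  Suppose that $u$ has exactly $k_u$ children in $T(x)$, with indices
  $i_1<\dots<i_{k_u}$. For $a<k_u$, the point $x$ lies in both
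  $F_{u,i_a}$ and $F_{u,i_{k_u}}$, so it lies on the wall $S_{u,i_a}$.
  The number of leaves of $T(x)$ is $1+\sum_u(k_u-1)$, where $u$ ranges
  over its internal nodes. The sum is at most the number of walls through
  $x$, which is at most $d$. \qed
\end{proof}

By (F3), there is a constant $c_2\geq1$ such that a nonzero polynomial
of degree at most $(d+1)D$ has at most $A=c_2D^d$ chambers. In
particular every node has at most $A$ children. The next lemma says
that following up to $d+1$ branches at once costs hardly more than
following one.

\begin{lemma}\label{lem:runs}
  There are at most $(L+1)^d\,\bigl((d+1)A\bigr)^{d(d+1)}A^L$ runs.
\end{lemma}
\begin{proof}
  A run is a sequence $W_0(x),\dots,W_L(x)$. The sizes of these sets are
  nondecreasing and lie between $1$ and $d+1$. So the size increases at
  no more than $d$ depths, and there are at most $(L+1)^d$ possibilities
  for the set of these depths. Fix this set and $W=W_\ell(x)$. We count
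  the possibilities for $W'=W_{\ell+1}(x)$.

  If $|W'|>|W|$, then $W'$ is a nonempty set of at most $d+1$ nodes among
  at most $(d+1)A$ children. There are at most $((d+1)A)^{d+1}$ such
  sets.

  If $|W'|=|W|$, then $W'$ consists of one child $(u,i_u)$ of each
  $u\in W$. The point $x$ is within distance $\rho$ of all the
  $\tau_{u,i_u}$. By~\eqref{eq:B} and~\eqref{eq:A}, these open chambers
  have a common point. Their intersection therefore contains a chamber of
  $\prod_{u\in W}P_u(X-v_u)$, a polynomial of degree at most $(d+1)D$.
  Distinct choices of $(i_u)$ give disjoint intersections. So there are
  at most $A$ possibilities. \qed
\end{proof}

\begin{proposition}\label{prop:general}
  Let $\Zc$ be a $(D,q,\lambda)$-splittable list of $n\geq2$ sets. Let
  $L=\lceil\log n/\log q\rceil$ and $K=D\lambda L$. There is a cell
  complex adapted to all members of $\Zc$, with at most
  $(c_2D^d)^LK^{O(1)}$ cells and with stars of size $K^{O(1)}$. The
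  complexity of its cells is bounded in terms of $d$, $b$ and $D$. It is
  refined by a triangulation with at most $(c_2D^d)^LK^{O(1)}$ simplices.
\end{proposition}
\begin{proof}
  Take the complex that Proposition~\ref{prop:glue} associates with the
  tree above. Let $x\in B$, let $u$ be a leaf of $T(x)$, and let
  $Z\in\Zc$. If $Z\notin\Zc_u$, then $Z$ is disjoint from $R_u$, which
  contains $\cell(x)$. If $Z\in\Zc_u$, the polynomials that define $Z$
  have constant signs on $\cell(x)$. So the complex is adapted to $Z$.

  A run has at most $(d+1)(L+1)$ nodes by Lemma~\ref{lem:width}. With
  Lemma~\ref{lem:leaves}, it follows that $\Qc(x)$ consists of $K^{O(1)}$
  polynomials of degree $D^{O(1)}$. Hence $\Qc(x)^*$ has $K^{O(1)}$ sign
  sets. The bounds on cells and stars now follow from
  Lemma~\ref{lem:runs} and Proposition~\ref{prop:glue}. The bound on
  complexity is item~3 of Proposition~\ref{prop:cad}, and the
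  triangulation is given by Lemma~\ref{lem:bary}. \qed
\end{proof}

\begin{proof}[Theorem~\ref{thm:main}]
  Let $D\geq c_1^2$. By Lemma~\ref{lem:split},
  Proposition~\ref{prop:general} applies with $q=D/c_1\geq\sqrt D$ and
  $\lambda=\mu$. We have $q^L\leq qn$ and $L\leq1+2\log n/\log D$, so
  \[
    (c_2D^d)^L=(c_2c_1^d)^Lq^{dL}\leq(c_2c_1^d)^L(Dn)^d .
  \]
  The numbers of cells and of simplices are thus at most
  \[
    n^d\cdot2^{O(\log n/\log D)}\cdot(D\mu\log n)^{O(1)},
  \]
  where the constants do not depend on $D$. For item~1, let $D$ be a
  large enough constant depending on $\eps$. For item~2, let $D$ be the
  larger of $c_1^2$ and $2^{\sqrt{\log n}}$, rounded up. \qed
\end{proof}

\subsection{On-the-fly algorithm}

We use the real RAM model, in which arithmetic operations, comparisons,
real roots of polynomials of bounded degree and uniformly random reals
have unit cost.

\begin{proposition}\label{prop:algo}
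  For fixed $d$, $b$, $\mu$ and $\eps$, a complex as in item~1 of
  Theorem~\ref{thm:main} can be computed, with its incidence relation, in
  expected time $O(n^{d+\eps})$.
\end{proposition}
\begin{proof}
  Here $D$ is a constant. We find the splitting polynomials by sampling,
  as in~\cite{AAEZ}. By Hardt's triviality theorem~\cite[Section~9.3]{BCR},
  the chambers of the polynomials of degree at most $D$ form finitely many
  semi-algebraic families. So for a sublist of bounded size, splitting is
  a fixed first-order condition on the coefficients, and a solution is
  found in constant time.

  For a longer sublist of $m$ members, draw a random sample of constant
  size $s\geq\mu D$ and split it. The sets of members met by the closure
  of a chamber form a set system of bounded VC-dimension. If $s$ is large
  enough, then with probability at least $1/2$ the sample estimates the
  density of all these sets within $1/D$~\cite{VC}. Each closed chamber
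  then meets at most $(c_1+2)m/D$ members. We check this in time $O(m)$,
  and repeat on failure. It only remains to replace $c_1$ by $c_1+2$ in
  the analysis.

  The bound $\theta$ costs constant time per member of each $\Zc_u$, and
  $\rho$ costs constant time per element of $\Wc_\ell$. The translations,
  the radii and the change of coordinates are drawn at random, and are
  suitable with probability $1$. By Lemma~\ref{lem:leaves}, the lists
  $\Zc_u$ have total size $O(LA^L)$.

  To obtain $\Wc_{\ell+1}$, consider each $W\in\Wc_\ell$. The nodes of $W$
  and their ancestors carry $O(\log n)$ polynomials of bounded degree. We
  compute a point $x$ in each of their sign sets, and record
  $W_{\ell+1}(x)$ whenever $x\in B$ and $W_\ell(x)=W$. At the end, for
  each run, we compute the completion of its polynomials and a point in
  each sign set. We keep the sign sets whose point has that run. To find
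  the star of a cell with point $y$, we go through the at most $2^{d+1}$
  runs contained in $T(y)$, and test $y$ against the relaxed conditions of
  their cells. Each of these tasks takes time $(\log n)^{O(1)}$ per element
  of $\Wc_\ell$ or per cell, and $|\Wc_\ell|\leq|\Wc_L|$. Running the
  construction with $\eps/2$ absorbs the logarithmic factors. \qed
\end{proof}

\section{Optimality and extensions}
\label{sec:ext}

We first show that neither the exponent nor the hypothesis of
Theorem~\ref{thm:main} can be dispensed with. We then give two other
uses of the construction.

\subsection{Lower bounds}

Take $n$ generic hyperplanes whose $\binom nd$ vertices lie in $B$.
These vertices have distinct sign vectors, so every adapted complex has
$\Omega(n^d)$ cells. The exponent $d$ is therefore optimal. Without a
bound on the multiplicity, the exponent is not even linear in $d$.

\begin{proposition}\label{prop:degenerate}
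  For $d\geq3$ and $b=2$, there are arrangements of arbitrarily large
  size $n$ for which every adapted cell complex has
  $\Omega(n^{\lfloor(d-1)^2/4\rfloor})$ cells.
\end{proposition}
\begin{proof}
  Let $k=\lfloor(d-1)/2\rfloor$ and $m=d-1-k$. Name the variables
  $X_1,\dots,X_k$, $Y_1,\dots,Y_m$ and $T$. For $r\geq2$, take the
  $n=mr+k+1$ polynomials
  \[
    T,\qquad Y_j-ar^{-j}T,\qquad Y_1+\dots+Y_m-X_iT,
  \]
  where $1\leq j\leq m$, $1\leq i\leq k$ and $a\in\{0,\dots,r-1\}$. Let
  $s=\sum_ja_jr^{-j}$ be one of the $r^m$ numbers with $m$ digits in base
  $r$ after the point. For each $i$, the set
  \[
    \{(x,y,t)\in B\mid t>0,\ x_i=s,\ y_j=a_jr^{-j}t\text{ for all }j\}
  \]
  is defined by signs of these polynomials, so it is a union of cells. The
  same holds for the intersection of its closure with $\{t=0\}$, which is
  $B\cap\{x_i=s,\ y=0,\ t=0\}$. Choose a value of $s$ for each $i$ and
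  intersect these $k$ sets. We get a single point, which must be a cell.
  There are $r^{mk}$ such points. \qed
\end{proof}

\subsection{Degenerate arrangements up to homotopy}

The obstruction above disappears if only homotopy types are required.

\begin{proposition}
  For every arrangement of $n$ polynomials, of any multiplicity, there is
  a simplicial complex with $n^d2^{O(\sqrt{\log n})}$ simplices and the
  following property. Every subset of $B$ defined from the conditions
  $f_i\geq0$ and $f_i\leq0$ by conjunctions and disjunctions is homotopy
  equivalent to a subcomplex.
\end{proposition}
\begin{proof}
  Let $g_1,\dots,g_{2n}$ be the polynomials $\pm f_i$. Consider the
  vectors $\delta\in\R^{2n}$ for which $d+1$ of the $g_i+\delta_i$ have a
  common zero. They form a set of dimension less than $2n$, so they lie in
  the zero set of a nonzero polynomial $H$. Choose $a\in\R^{2n}$ with
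  positive entries and $H(a)\neq0$. For all small $t>0$ we have
  $H(ta)\neq0$, so the arrangement $(g_i+ta_i)$ is in general position.

  Given a formula, replace each condition $g_i\geq0$ by the function
  $-g_i/a_i$, conjunctions by $\max$ and disjunctions by $\min$. This
  gives one of finitely many continuous semi-algebraic functions $\psi$ on
  $B$, and the formula defines $\{\psi\leq0\}$. By the triangulation of
  semi-algebraic functions~\cite[Section~9.2]{BCR}, this set is a
  deformation retract of $\{\psi\leq t\}$ for small $t>0$. The latter set
  is closed and is defined by signs of the $g_i+ta_i$. It is therefore a
  subcomplex of the triangulation that Theorem~\ref{thm:main} gives for
  this arrangement. \qed
\end{proof}

\subsection{Polygonal links}
\label{sec:links}

A polygonal link is a finite union of disjoint simple closed polygons in
$\R^3\subset S^3$. Let $t(\Lambda)$ be the least number of tetrahedra in
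a triangulation of $S^3$, not necessarily linear, in which the link
$\Lambda$ is a subcomplex. Let $\|\Lambda\|$ be the simplicial volume of
its exterior. We quote three facts from~\cite[Chapter~6]{Thurston}: for
a hyperbolic manifold, simplicial volume is a positive constant times
the volume; it is multiplicative in finite covers; and it does not
increase under Dehn filling. Two barycentric subdivisions give a
triangulation of the exterior, so $\|\Lambda\|=O(t(\Lambda))$.

With $n$ edges, a planar diagram may have $\Theta(n^2)$ crossings. Our
construction does better, with the exponent that polynomial partitioning
also yields for depth cycles among lines~\cite{AS}.

\begin{theorem}
  Every polygonal link $\Lambda$ with $n$ edges satisfies
  $t(\Lambda)\leq n^{3/2}2^{O(\sqrt{\log n})}$. For all large $n$, some
  link with at most $n$ edges satisfies $\|\Lambda\|=\Omega(n^{3/2})$.
  Hence the maxima of $t(\Lambda)$ and of $\|\Lambda\|$ over these links
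  are both $n^{3/2+o(1)}$.
\end{theorem}
\begin{proof}
  \emph{Upper bound.} Let $d=3$ and $b=4$. Scaling and a small
  perturbation do not change the type of the link. So we assume that it
  lies inside $B$, and that the $3n$ coordinates of its vertices are
  algebraically independent over $\Q$.

  Take $m$ edges and apply Theorem~\ref{thm:guth} to their supporting
  lines. Each chamber of the resulting polynomial meets $O(m/D^2)$ of
  these edges. Let $F$ be the real closure in $\R$ of the field generated
  by its coefficients. Its transcendence degree is at most
  $e=\binom{D+3}3$. After discarding at most $e$ vertex coordinates, the
  others are thus algebraically independent over $F$. Call an edge bad if
  one of its ends has a discarded coordinate. There are at most $2e$ bad
  edges.

  For a chamber $\tau$, consider the pairs of points whose segment meets
  $\cl\tau$ but not $\tau$. This subset of $\R^6$ is semi-algebraic and
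  defined over $F$. It has empty interior, since arbitrarily small
  translations make such a segment meet $\tau$. By (F1), an edge that
  meets $\cl\tau$ but not $\tau$ is bad. So the edges form a
  $(D,D^2/c_3,2e)$-splittable list, for a constant $c_3$ and all large
  $D$.

  We apply Proposition~\ref{prop:general} with $q=D^2/c_3$ and $D$ of
  order $2^{\sqrt{\log n}}$. Then $L=O(\sqrt{\log n})$ and
  $(c_2D^3)^L\leq2^{O(L)}(qn)^{3/2}$. This gives a triangulation of $B$ of
  the stated size, in which $\Lambda$ is a subcomplex. Coning the boundary
  of $B$ gives $S^3$.

  \emph{Lower bound.} In the torus $\R^3/\mathbb Z^3$, consider the three
  circles
  \[
    \{y=0,\ z=\tfrac12\},\qquad\{z=0,\ x=\tfrac12\},\qquad
    \{x=0,\ y=\tfrac12\}.
  \]
  Their complement $M$ is homeomorphic to that of the Borromean rings, and
  is hyperbolic~\cite{HP}. Remove from the torus the open square tubes of
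  half-width $1/10$ around them. Fix a piecewise linear embedding
  $\varphi$ of what remains into $\R^3$, whose image is an exterior in
  $S^3$ of a polygonal Borromean link $\Lambda_0$.

  The preimage of the three circles under multiplication by an integer
  $r\geq1$ consists of $3r^2$ circles parallel to the axes. Their
  complement is an $r^3$-fold cover of $M$. Apply to each coordinate a
  homeomorphism of $\R/\mathbb Z$ that sends all multiples of $1/(2r)$
  into $(\frac15,\frac3{10})$. The circles stay parallel to the axes, and
  each now has two constant coordinates in this interval. A point of a
  closed tube has two coordinates outside it, so the circles avoid the
  tubes.

  The map $\varphi$ has finitely many linear pieces and does not depend on
  $r$, so it sends each circle to a polygon with $O(1)$ edges. Together
  with $\Lambda_0$, these polygons form a link $\Lambda_r$ with $O(r^2)$
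  edges. Putting the three tubes back is a Dehn filling of $\Lambda_0$. It
  turns the complement of $\Lambda_r$ into the $r^3$-fold cover of $M$.
  Hence $\|\Lambda_r\|\geq r^3\|\Lambda_0\|$, with $\|\Lambda_0\|>0$. \qed
\end{proof}

\section{Conclusion}
\label{sec:conc}

Cylindrical decompositions computed on the fly along a tree of closed
guards glue into one cell complex. For arrangements in general position,
this lowers the exponent in the size of a triangulation from
$2^{O(d)}$ to the optimal value $d$. It also determines the exponent
$3/2$ for polygonal links. We have not removed the factor
$2^{O(\sqrt{\log n})}$, nor the dependence on $\eps$ of the complexity of
the cells. Both come from the constant factor lost at each level of the
tree, and it would be interesting to know whether $O(n^d)$ simplices
always suffice in general position.

\end{document}
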